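\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Rm}{\mathrm{Rm}}

\title[Energy cascades for Schr\"odinger maps]{Energy cascades for the Landau--Lifshitz equation and Schr\"odinger maps on tori}
\author{Claude}
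\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Landau--Lifshitz equation
$$\partial_t u=u\times\Delta u,\qquad u(t,x)\in\Sp^2,\quad x\in\R^d/2\pi\Z^d,\quad d\geq2 .$$
For every $s>0$, $s\neq1$, we construct smooth solutions which start arbitrarily close to a constant in $H^s$ and later become arbitrarily large in $H^s$. The same holds for Schr\"odinger maps into every compact K\"ahler manifold which is not flat. Moreover, on almost every flat torus and at every energy level, an arbitrarily large proportion of the energy can move to frequencies which exceed the initial ones by any prescribed factor.

The proof uses a resonant set made of many binary trees and a few low modes. The low modes act as catalysts, and they reduce the resonant dynamics on the trees to a dyadic shell model.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}
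Let $\T=\R^d/\Lc$ be a flat torus of dimension $d\geq2$, and let $(N,g,J)$ be a compact K\"ahler manifold, embedded in some Euclidean space. This paper deals with the Schr\"odinger map equation
\begin{equation}\label{SM}
\left\{
\begin{aligned}
&\partial_t u=J(u)\sum_{j=1}^d D_j\partial_j u,\qquad u:[0,T]\times\T\to N,\\
&u(0,x)=u_0(x),
\end{aligned}
\right.
\end{equation}
where $D$ is the covariant derivative along $u$. For the round sphere it is the Landau--Lifshitz equation of an isotropic ferromagnet,
\begin{equation}\label{LL}
\partial_t u=u\times\Delta u .
\end{equation}
A smooth datum gives a unique smooth local solution (see \cite{DW,McG}, and \cite{TZ} for rougher data), and the energy
$$\Ec(u)=\frac1{|\T|}\int_\T|\nabla u|_g^2\,dx$$
is conserved. Its minimisers are the constant maps.

If $N$ is flat, then \eqref{SM} is locally the linear Schr\"odinger equation, and each Fourier mode keeps its energy. If $N$ is curved, the modes interact. We ask whether this interaction can carry a small perturbation of a constant map far away in $H^s$. Let us recall what is known.

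On $\R^d$ it cannot. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} proved that solutions of \eqref{LL} which are small in $\dot H^{d/2}$ are global and that their higher norms remain comparable to the initial ones. Li \cite{Li} extended the small data theory to compact K\"ahler targets. In dimension one, \eqref{LL} is completely integrable \cite{Tak}, and its conservation laws control the derivatives of $u$.

On tori, most results concern the cubic equation $i\partial_tv+\Delta v=|v|^2v$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found solutions on the square two-torus whose $H^s$ norm, $s>1$, goes from arbitrarily small to arbitrarily large. Guardia and Kaloshin \cite{GK} estimated the time of growth, and Giuliani and Guardia \cite{GG} treated irrational tori which are well approximated by rational ones. Very recently Chen \cite{Chen} obtained solutions whose norm tends to infinity.

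For quasilinear equations, growth has been proved for a fractional model on the circle \cite{MM}, for water waves with constant vorticity \cite{LMMT}, and, at high regularity, for a class of quasilinear defocusing cubic Schr\"odinger equations on the two-torus \cite{CGIS}. This last work is the closest to ours. To our knowledge the question was open for \eqref{LL}, for every $s>1$ and every $d\geq2$.

The answer will involve the frequency lattice
$$\Lc^*=\{k\in\R^d:\ k\cdot x\in2\pi\Z\ \text{ for all }x\in\Lc\}.$$

\begin{defi}\label{def.torus}
Let $s>0$. The torus $\T$ is \emph{$s$-resonant} if there exist a positive definite quadratic form $Q$ on $\R^2$ with rational coefficients, vectors $e_n,f_n\in\Lc^*$ and numbers $\lambda_n\to+\infty$ such that the forms
$$Q_n(m_1,m_2)=\lambda_n^{-2}\,|m_1e_n+m_2f_n|^2$$
satisfy $Q_n=Q+o(\lambda_n^{-2s})$.
\end{defi}

\begin{exem}\label{ex.tori}
The standard torus and the hexagonal torus are $s$-resonant for all $s$. So is any torus for which $\Lc^*$ contains two independent vectors $e,f$ whose Gram matrix is proportional to a rational matrix: take $(e_n,f_n)=(ne,nf)$. We check in Appendix \ref{AppB} that
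\begin{enumerate}[(i)]
\item every flat torus is $s$-resonant for $0<s<1$;
\item almost every flat torus is $1$-resonant;
\item the tori of a dense $G_\delta$ set are $s$-resonant for all $s$.
\end{enumerate}
\end{exem}

\subsection{The main results}
In the whole paper, $o$ is a point of $N$ at which the curvature tensor does not vanish. On the sphere, any point will do.

\begin{theo}\label{thm1}
Let $s>0$, $s\neq1$, and let $\T$ be $s$-resonant. For all $\delta,K>0$ there exist $T>0$ and a smooth solution $u$ of \eqref{SM} on $[0,T]\times\T$ such that
$$\|u(0)-o\|_{H^s(\T)}\leq\delta\qquad\text{and}\qquad\|u(T)-o\|_{H^s(\T)}\geq K.$$
Moreover $|u(t,x)-o|\leq\delta$ on $[0,T]\times\T$.
\end{theo}

The value $s=1$ is excluded by the conservation of the energy. The next result shows that the energy itself can be displaced almost entirely. We write $z=\sum_{k\in\Lc^*}\hat z_k\,e^{ik\cdot x}$ for the expression of $u$ in holomorphic normal coordinates centred at $o$. Then
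$$\Ec(u)=\big(1+O(\|z\|_{L^\infty}^2)\big)\sum_k|k|^2|\hat z_k|^2 .$$

\begin{theo}\label{thm2}
Let $\T$ be $1$-resonant, let $R>1$ and $0<\eta<1$. There exists $C>0$ with the following property. For all $E,\delta>0$ one can find $\lambda>0$, a time $T\leq C/E$ and a smooth solution of \eqref{SM} on $[0,T]\times\T$, with $\Ec(u)=E$ and $|u-o|\leq\delta$, such that
$$\hat z_k(0)=0\ \text{ for }|k|\geq\lambda,\qquad\sum_{|k|\geq R\lambda}|k|^2|\hat z_k(T)|^2\geq(1-\eta)E .$$
\end{theo}

When $N$ is flat and $s>d/2$, a solution which is close to a constant in $H^s$ stays in a Euclidean chart, in which its $H^s$ norm is conserved. Theorem \ref{thm1} therefore gives a characterisation.

\begin{coro}
Let $\T=\R^d/2\pi\Z^d$ with $d\geq2$, and let $s>d/2$. The constant maps are all Lyapunov stable in $H^s$, among smooth solutions of \eqref{SM}, if and only if $N$ is flat.
\end{coro}

\begin{rema}
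Our solutions only see a small neighbourhood of $o$. Hence both theorems also hold for maps into the hyperbolic plane, which is locally isometric to a compact surface. On the other hand, we do not construct a single unbounded orbit, we do not estimate $T$ in terms of $K$, and for $s>1$ we say nothing about tori which are not $s$-resonant.
\end{rema}

Let us describe the proof. As in \cite{CKSTT,GT}, we restrict the resonant part of the equation to a finite set of modes which is closed under resonances. As in \cite{CKSTT}, the resonances are rectangles, and the set is built by generic choices of rational points on circles.

However, the toy model of \cite{CKSTT} is not available here. A rectangle with a diagonal $[k_1,k_2]$ carries the coefficient $k_1\cdot k_2$. This coefficient changes from one rectangle to another, which destroys the symmetry inside a generation. It also vanishes when one vertex is the origin, and these are the rectangles on which the growth in \cite{CKSTT} and the cascade of Carles and Faou \cite{CF} are modelled.

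We put that vertex at a small nonzero frequency $p$, with an amplitude of size $1/|p|$ which compensates for the small coefficient. Such a mode would have a nonlinear frequency of order one, and this would stop the transfer. We cancel this frequency by means of three other low modes. The resulting group of four modes, which we call a catalyst, lets two nearly orthogonal waves merge into one, while being almost unaffected itself. On a binary tree of such mergers we obtain a truncated dyadic model of the type studied by Katz and Pavlovi\'c \cite{KP}, in which all the energy converges to the root. No shadowing argument is needed. Finally, the same catalysts serve a very large number of trees, so that their share of each Sobolev norm is negligible.

\subsection{Plan of the paper}
Section \ref{Sect2} contains the construction of the set of frequencies. In Section \ref{Sect3} we write down the resonant system associated with \eqref{SM}. Its restriction to this set is analysed in Section \ref{Sect4}. In Section \ref{Sect5} we return to \eqref{SM} and prove the theorems. An energy estimate and the assertions of Example \ref{ex.tori} are proved in the appendices.

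\section{Preliminaries: Arithmetic of rectangles}\label{Sect2}

Fix a positive definite quadratic form $Q$ on $\R^2$ with rational coefficients. For vectors of $\R^2$, the notations $k\cdot l$ and $|k|$, as well as angles and circles, refer to $Q$. We identify this Euclidean plane isometrically with $\C$, and we denote by $V$ the dense subset $\Q^2$.

\begin{lemm}\label{lem.rect}
Assume that
\begin{equation}\label{res}
k_1+k_2=k_3+k,\qquad|k_1|^2+|k_2|^2=|k_3|^2+|k|^2 .
\end{equation}
Then $k_1\cdot k_2=k_3\cdot k$. Moreover, either $\{k_1,k_2\}=\{k_3,k\}$, or $[k_1,k_2]$ and $[k_3,k]$ are the diagonals of a nondegenerate rectangle. Conversely, both cases satisfy \eqref{res}.
\end{lemm}

\begin{proof}
The first claim follows by squaring the first relation. Under this relation we have
$$|k_1|^2+|k_2|^2-|k_3|^2-|k|^2=-2(k_1-k_3)\cdot(k_2-k_3),$$
which gives the other claims.
\end{proof}

From now on, triangles and rectangles are nondegenerate. A finite set $\Lambda\subset V$ is called \emph{closed} if each right triangle with vertices in $\Lambda$ is part of a rectangle with vertices in $\Lambda$. By Lemma \ref{lem.rect}, if $\Lambda$ is closed and \eqref{res} holds with $k_1,k_2,k_3\in\Lambda$, then $k\in\Lambda$. There are two ways to enlarge a closed set.

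\begin{lemm}\label{lem.add}
Let $\Lambda$ be closed. For $x$ in a subset of $V$ which is dense in the plane, the points $x$ and $-x$ are distinct, do not belong to $\Lambda$, and are not vertices of any right triangle of $\Lambda\cup\{x,-x\}$. In particular, $\Lambda\cup\{x\}$ and $\Lambda\cup\{x,-x\}$ are closed and have the same rectangles as $\Lambda$.
\end{lemm}

\begin{proof}
A right triangle $\{\pm x,a,b\}$ with $a,b\in\Lambda$ forces $x$ to lie on one of finitely many lines and circles. A right triangle $\{x,-x,a\}$ forces $|x|=|a|$ or $|x|^2=\pm a\cdot x$. So it is enough to remove from $V$ finitely many lines, circles and points.
\end{proof}

\begin{lemm}\label{lem.split}
Let $\Lambda$ be closed. Let $k\neq p$ be points of $\Lambda$ such that $[k,p]$ is not a diagonal of a rectangle of $\Lambda$, and let $\Cc$ be the circle with diameter $[k,p]$. For $x$ in a subset of $\Cc\cap V$ which is dense in $\Cc$, the following holds. The points $x$ and $x'=k+p-x$ are not in $\Lambda$, the set $\Lambda\cup\{x,x'\}$ is closed, and its only new rectangle is the one with diagonals $[k,p]$ and $[x,x']$.
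\end{lemm}

\begin{proof}
Let $c=(k+p)/2$. Since $Q$ is rational, the points
$$k-2\,\frac{(k-c)\cdot w}{|w|^2}\,w,\qquad w\in V\setminus\{0\},$$
belong to $\Cc\cap V$, and they are dense in $\Cc$. Next, $\Cc\cap\Lambda=\{k,p\}$. Indeed, a third point would give a right triangle with hypotenuse $[k,p]$, hence a rectangle with this diagonal.

Take $x\in\Cc\cap V$ different from $k$ and $p$. We examine the right triangles which have a new vertex. Below, $a$ and $b$ are points of $\Lambda$.

$\bullet$ Consider $\{x,a,b\}$. If the right angle is at $a$ or at $b$, then $x$ lies on a given line. If it is at $x$, then $x$ lies on the circle with diameter $[a,b]$, which is different from $\Cc$ unless $\{a,b\}=\{k,p\}$. The triangles $\{x',a,b\}$ are treated in the same way.

$\bullet$ Consider $\{x,x',a\}$. If the right angle is at $a$, then $a\in\Cc$, so that $a\in\{k,p\}$. If it is at $x$, then $(a-x)\cdot(c-x)=0$. Thus $x$ lies on a given circle through $c$, which is different from $\Cc$. The same applies to $x'$.

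After discarding finitely many $x$, all new right triangles are therefore contained in the rectangle $\{k,x,p,x'\}$.
\end{proof}

Let $h\geq1$. We consider the binary tree of the words $v$ in the letters $+,-$ whose length satisfies $|v|\leq h$, and we set
$$k^\circ_\emptyset=1,\qquad k^\circ_{v\pm}=\frac{1\pm i}2\,k^\circ_v,\qquad\text{so that}\quad|k^\circ_v|^2=2^{-|v|}.$$

\begin{prop}[The set of frequencies]\label{prop.set}
For all integers $h,M\geq1$ and all $0<\rho<1$ there is a closed set $\Lambda\subset V$, made of distinct points
$$k^\mu_v\quad(|v|\leq h,\ 1\leq\mu\leq M),\qquad\pm p_v,\ \pm q_v\quad(|v|<h),$$
with the following properties.
\begin{enumerate}[(i)]
\item The rectangles of $\Lambda$ are exactly those with diagonals
$$[p_v,-p_v],\ [q_v,-q_v]\qquad\text{or}\qquad[k_v^\mu,p_v],\ [k^\mu_{v+},k^\mu_{v-}],$$
where $|v|<h$ and $1\leq\mu\leq M$. In particular $|q_v|=|p_v|$.
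\item We have $|k_v^\mu-k_v^\circ|\leq(3h+1)\rho$ and $\big|p_v-\rho k_v^\circ/|k_v^\circ|\big|\leq\rho^2$.
\end{enumerate}
\end{prop}

\begin{proof}
We start from the empty set. For each $v$ with $|v|<h$ in turn, we add $\pm p_v$ by Lemma \ref{lem.add}, with $p_v$ as in (ii). We then add $\pm q_v$ by Lemma \ref{lem.split}, applied to $[p_v,-p_v]$. Next we add the $M$ points $k^\mu_\emptyset$ by Lemma \ref{lem.add}, each within distance $\rho$ of $1$.

We continue by increasing length of $v$. Suppose that $k=k_v^\mu$ has been placed, that $|v|<h$, and that the points $k^\mu_{v\pm}$ have not been placed yet. Then $k$ belongs to at most one rectangle, and the opposite vertex is its sibling in the tree. Thus $[k,p_v]$ is not a diagonal and Lemma \ref{lem.split} applies. We choose $k^\mu_{v+}=x$ within distance $\rho$ of the point
$$\frac{1+i}2\,k+\frac{1-i}2\,p_v\in\Cc,$$
and we set $k^\mu_{v-}=x'$. Since $|p_v|\leq2\rho$, we obtain $|k^\mu_{v\pm}-k^\circ_{v\pm}|\leq|k-k_v^\circ|+3\rho$, and (ii) follows by induction.
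\end{proof}

\section{The resonant system}\label{Sect3}

\subsection{Formulation in normal coordinates}
Let $m$ be the complex dimension of $N$. We denote by $\langle\cdot,\cdot\rangle$ the Hermitian product of $\C^m$, linear in its first argument. In holomorphic normal coordinates $z\in\C^m$ centred at $o$, the metric has the classical expansion
$$g_z(X,X)=|X|^2-S(X,z;X,z)+O(|z|^3|X|^2).$$
Here $S(X,Y;Z,W)$ is the curvature tensor at $o$, up to a numerical factor. It is linear and symmetric in $(X,Y)$, antilinear and symmetric in $(Z,W)$, and
\begin{equation}\label{symS}
\ov{S(X,Y;Z,W)}=S(Z,W;X,Y).
\end{equation}
Define $F$ by $\langle F(X,Y,Z),W\rangle=S(X,Y;Z,W)$. The Christoffel symbols are then
$$\Gamma_z(X,Y)=-F(X,Y,z)+O(|z|^2|X||Y|).$$
Equation \eqref{SM} reads $\partial_tz=i\big(\Delta z+\sum_j\Gamma_z(\partial_jz,\partial_jz)\big)$, that is,
\begin{equation}\label{eq.z}
i\partial_tz+\Delta z=\sum_jF(\partial_jz,\partial_jz,z)+O(|z|^2|\nabla z|^2).
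\end{equation}

\begin{exem}
For \eqref{LL} in the stereographic coordinate, the right hand side is $2\bar z\,(1+|z|^2)^{-1}\sum_j(\partial_jz)^2$.
\end{exem}

\begin{lemm}\label{lem.dir}
There exist a unit vector $\xi\in\C^m$ and a real number $\kappa\neq0$ such that $F(\xi,\xi,\xi)=\kappa\xi$.
\end{lemm}

\begin{proof}
The function $H(X)=S(X,X;X,X)$ is real. It determines $S$ by polarisation, so it is not identically zero. Let $\xi$ maximise $|H|$ on the unit sphere. Since $dH(\xi)Y=4\,\mathrm{Re}\langle F(\xi,\xi,\xi),Y\rangle$, the Lagrange condition gives $F(\xi,\xi,\xi)=\kappa\xi$, and then $\kappa=H(\xi)\neq0$.
\end{proof}

\subsection{Reduction to two variables}\label{Sect32}
Let $e_n,f_n,\lambda_n,Q_n$ and $Q$ be as in Definition \ref{def.torus}. We only consider large $n$, so that $Q_n$ is positive definite. On $\T^2=\R^2/2\pi\Z^2$, with characters $\chi_k$, $k\in\Z^2$, we put the flat metric whose Laplacian has the symbol $-Q_n(k)$. If $U(t,y)$ is a Schr\"odinger map for this metric, then by the chain rule
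\begin{equation}\label{lift}
u(t,x)=U\big(\lambda_n^2t,\ (e_n\cdot x,\ f_n\cdot x)\big)
\end{equation}
solves \eqref{SM} on $\T$. The mode $k=(m_1,m_2)$ of $U$ becomes the mode $m_1e_n+m_2f_n$ of $u$. This correspondence is injective, and
\begin{equation}\label{length}
|m_1e_n+m_2f_n|=\lambda_nQ_n(k)^{1/2}=\lambda_n|k|\,(1+o(1)).
\end{equation}

We write the coordinates of $U$ in the form
\begin{equation}\label{ansatz}
z(t,y)=\eps\sum_{k\in\Z^2}a_k(\eps^2t)\,e^{-itQ_n(k)}\chi_k(y),\qquad a_k\in\C^m .
\end{equation}
With the slow time $\tau=\eps^2t$, equation \eqref{eq.z} becomes
\begin{equation}\label{eq.a}
i\dot a_k=-\sum_{k_1+k_2=k_3+k}Q_n(k_1,k_2)\,F(a_{k_1},a_{k_2},a_{k_3})\,e^{-i\Omega_n\tau/\eps^2}+r_k .
\end{equation}
Here $Q_n(\cdot,\cdot)$ is the polar form of $Q_n$,
$$\Omega_n=Q_n(k_1)+Q_n(k_2)-Q_n(k_3)-Q_n(k),$$
and $\|r\|_{\ell^2}\leq C\eps^{-3}\|z\|_{C^1}^4$ as long as $z$ is small.

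Let $\Rc(k)$ be the set of triples $(k_1,k_2,k_3)\in(\Z^2)^3$ which satisfy \eqref{res}. The \emph{resonant system} is
\begin{equation}\label{RS}
i\dot a_k=-\sum_{\Rc(k)}(k_1\cdot k_2)\,F(a_{k_1},a_{k_2},a_{k_3}),\qquad k\in\Z^2 .
\end{equation}
It is invariant under $a(\tau)\mapsto c\,a(c^2\tau)$ for $c>0$. We call a solution \emph{finite} if it is supported in a finite set independent of $\tau$.

\subsection{Description of the resonant system on a closed set}
To a closed set $\Lambda\subset V$ we associate the scalar system
\begin{equation}\label{eq.b}
i\dot b_k=|k|^2|b_k|^2b_k-2\sum(k\cdot k_3)\,b_{k_1}b_{k_2}\ov{b_{k_3}},\qquad k\in\Lambda .
\end{equation}
The sum has one term for each rectangle of $\Lambda$ with vertex $k$, whose diagonals are denoted by $[k_1,k_2]$ and $[k_3,k]$.

\begin{lemm}\label{lem.scalar}
Let $b$ solve \eqref{eq.b}, and let $\ell\geq1$ be an integer such that $\ell\Lambda\subset\Z^2$. Then \eqref{RS} has a solution $a$, supported in $\ell\Lambda$, such that
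$$|a_{\ell k}(\tau)|=|\kappa|^{-1/2}\ell^{-1}|b_k(\tau)|,\qquad k\in\Lambda .$$
\end{lemm}

\begin{proof}
System \eqref{eq.b} is unchanged if the frequencies are multiplied by $\ell$ and the amplitudes are divided by $\ell$. So we may assume that $\ell=1$. Set
$$P(\tau)=\sum_{l\in\Lambda}l\,|b_l(\tau)|^2,\qquad\alpha_k(\tau)=b_k(\tau)\exp\Big(2i\int_0^\tau k\cdot P\Big),$$
and $\alpha_k=0$ for $k\notin\Lambda$. We claim that
$$i\dot\alpha_k=-\sum_{\Rc(k)}(k_1\cdot k_2)\,\alpha_{k_1}\alpha_{k_2}\ov{\alpha_{k_3}},\qquad k\in\Z^2 .$$
For $k\notin\Lambda$ both sides vanish, because $\Lambda$ is closed. For $k\in\Lambda$, the triples with $\{k_1,k_2\}=\{k_3,k\}$ contribute $-2(k\cdot P)\alpha_k+|k|^2|\alpha_k|^2\alpha_k$ to the right hand side. Each rectangle is counted twice, with the coefficient $k_1\cdot k_2=k\cdot k_3$. Since the phase in the definition of $\alpha_k$ is linear in $k$, the claim follows from \eqref{eq.b}.

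By Lemma \ref{lem.dir}, we may now take $a_k=\kappa^{-1/2}\alpha_k\xi$ if $\kappa>0$, and $a_k=|\kappa|^{-1/2}\ov{\alpha_k}\,\xi$ if $\kappa<0$.
\end{proof}

\section{The model equation}\label{Sect4}

We study \eqref{eq.b} on the set $\Lambda$ of Proposition \ref{prop.set}. Denote by $b_v^\mu$ the amplitude of the mode $k_v^\mu$, and set
$$(B_{v,1},B_{v,2},B_{v,3},B_{v,4})=|p_v|\,(b_{p_v},b_{-p_v},b_{q_v},b_{-q_v}),\qquad c_v^\mu=\frac{2\,k_v^\mu\cdot p_v}{|p_v|}.$$
If $w$ is the parent of $v$ and $v'$ is its sibling, the equations on the trees are
\begin{equation}\label{eq.tree}
i\dot b_v^\mu=|k_v^\mu|^2|b_v^\mu|^2b_v^\mu-c_v^\mu\,\ov{B_{v,1}}\,b^\mu_{v+}b^\mu_{v-}-c_w^\mu\,B_{w,1}\,b_w^\mu\,\ov{b^\mu_{v'}} .
\end{equation}
The second term is absent when $|v|=h$, and the third one is absent when $v=\emptyset$. For each $v$ with $|v|<h$, dropping the index $v$ from $B$, the equations of the catalyst are
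\begin{equation}\label{eq.cat}
\left\{
\begin{aligned}
i\dot B_1&=|B_1|^2B_1+2B_3B_4\ov{B_2}-G_v,\\
i\dot B_2&=|B_2|^2B_2+2B_3B_4\ov{B_1},\\
i\dot B_3&=|B_3|^2B_3+2B_1B_2\ov{B_4},\\
i\dot B_4&=|B_4|^2B_4+2B_1B_2\ov{B_3},
\end{aligned}
\right.
\qquad G_v=|p_v|^2\sum_{\mu=1}^Mc_v^\mu\,b^\mu_{v+}b^\mu_{v-}\ov{b_v^\mu}.
\end{equation}
Let $c_j=2^{1-j/2}$. By Proposition \ref{prop.set} (ii), for fixed $h$ and as $\rho\to0$ we have
\begin{equation}\label{coef}
|k_v^\mu|^2=2^{-|v|}+O(\rho),\qquad c_v^\mu=c_{|v|}+O(\rho),\qquad|p_v|=\rho+O(\rho^2),
\end{equation}
uniformly in $M$ and $\mu$. The \emph{model equation} is the system \eqref{eq.tree}--\eqref{eq.cat} in which $|k_v^\mu|^2$, $c_v^\mu$ and $G_v$ are replaced by $2^{-|v|}$, $c_{|v|}$ and $0$.

\subsection{The catalysts}

\begin{lemm}\label{lem.cat}
When $G_v=0$, system \eqref{eq.cat} has a solution such that $B_1(\tau)=i$ and $|B_j(\tau)|\leq1$ for all $\tau$ and $j$.
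\end{lemm}

\begin{proof}
We look for a solution of the form
$$B_1=i,\qquad B_2=i\beta e^{-2i\omega\tau},\qquad B_3=B_4=i\sqrt y\,e^{-i\omega\tau},$$
with $\beta,\omega\in\R$ and $y>0$. The system is equivalent to
$$0=1+2y\beta,\qquad2\omega\beta=\beta^3+2y,\qquad\omega=y+2\beta .$$
The first and the last equations give $\beta=-1/(2y)$ and $\omega=y-1/y$. The second one becomes
$$\frac1{4y^2}-4y^2-2y+\frac2y=0 .$$
The left hand side equals $3$ at $y=1/2$ and $-15/4$ at $y=1$. Hence there is a root $y\in(1/2,1)$, for which $|\beta|<1$.
\end{proof}

\subsection{The dyadic system}
In the model equation, we put every catalyst on the solution of Lemma \ref{lem.cat}. Given $0<\gamma\leq1$, we look for a solution of the form
\begin{equation}\label{sym}
b_v^\mu(\tau)=\gamma\,x_{|v|}(\gamma\tau).
\end{equation}
This leads to the following system for $x(\sigma)\in\C^{h+1}$:
\begin{equation}\label{dyadic}
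\frac{dx_j}{d\sigma}=c_jx_{j+1}^2-c_{j-1}x_{j-1}\ov{x_j}-i\gamma2^{-j}|x_j|^2x_j,\qquad0\leq j\leq h,
\end{equation}
where $x_{-1}=x_{h+1}=0$. The sum $\sum_j|x_j|^2$ is conserved, since its derivative telescopes. We take the initial condition
$$x_h(0)=1,\qquad x_j(0)=0\quad\text{for }j<h .$$

\begin{lemm}\label{lem.dyadic}
For all $h\geq1$ and $0<\eta<1$ there exist $0<\gamma\leq1$ and $\sigma_\star>0$ such that $|x_0(\sigma_\star)|^2>1-\eta$.
\end{lemm}

\begin{proof}
By continuous dependence on $\gamma$, it suffices to show that $x_0(\sigma)\to1$ as $\sigma\to+\infty$ when $\gamma=0$. In this case the solution is real and stays on the unit sphere. Since $dx_0/d\sigma=c_0x_1^2$, the function $x_0$ increases to a limit $x_\infty\geq0$.

Consider an orbit contained in the $\omega$-limit set. On this orbit $x_0\equiv x_\infty$, hence $x_1\equiv0$. If $x_j\equiv0$ for some $1\leq j<h$, the $j$-th equation gives $x_{j+1}\equiv0$. Thus $x_1,\dots,x_h$ all vanish on this orbit, and $x_\infty=1$.
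\end{proof}

\subsection{Cascades for the resonant system}
We write $[a]_s^2=\sum_k|k|^{2s}|a_k|^2$.

\begin{prop}\label{prop.cascade}
Let $R>1$.
\begin{enumerate}[(i)]
\item For each $s>0$, $s\neq1$, there exist $\tau_\star>0$ and a finite solution $a$ of \eqref{RS} on $[0,\tau_\star]$ such that $[a(\tau_\star)]_s\geq R\,[a(0)]_s>0$.
\item For each $0<\eta<1$ there exist $r,\tau_\star>0$ and a finite solution $a$ of \eqref{RS} on $[0,\tau_\star]$ such that
$$a_k(0)=0\ \text{ for }|k|\geq r,\qquad[a(0)]_1=1,\qquad\sum_{|k|>Rr}|k|^2|a_k(\tau_\star)|^2>1-\eta .$$
\end{enumerate}
\end{prop}

\begin{proof}
Fix $h$ and $\eta$. Let $\gamma$ and $\sigma_\star$ be given by Lemma \ref{lem.dyadic}, and set $\tau_\star=\sigma_\star/\gamma$. These parameters stay fixed, while $\rho\to0$ and
$$M=\Big\lfloor\frac1{\rho^2|\log\rho|}\Big\rfloor .$$
Let $Y^\circ$ be the solution of the model equation given by Lemma \ref{lem.cat} and \eqref{sym}. Let $Y=(b_v^\mu,B_{v,j})$ be the solution of \eqref{eq.tree}--\eqref{eq.cat} with $Y(0)=Y^\circ(0)$.

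We use the maximum norm over all the components, so that $\|Y^\circ(\tau)\|\leq1$. Each component of the model vector field is a sum of at most three cubic monomials, with coefficients of modulus at most $2$. On the ball $\|Y\|\leq2$ its Lipschitz constant is therefore bounded independently of $M$. On this ball, by \eqref{coef}, the true vector field differs from the model one by $O(\rho+M\rho^2)=o(1)$. Gronwall's lemma gives
\begin{equation}\label{close}
\sup_{0\leq\tau\leq\tau_\star}\|Y(\tau)-Y^\circ(\tau)\|\longrightarrow0\qquad(\rho\to0).
\end{equation}

Let $s>0$. The catalysts contribute $O(\rho^{2s-2})=o(M)$ to $[b]_s^2$. There are $2^jM$ modes $k_v^\mu$ with $|v|=j$, and their lengths tend uniformly to $2^{-j/2}$. So \eqref{close} implies
\begin{equation}\label{limit}
\frac{[b(\tau)]_s^2}{M\gamma^2}\longrightarrow\sum_{j=0}^h2^{j(1-s)}|x_j(\gamma\tau)|^2,\qquad0\leq\tau\leq\tau_\star,
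\end{equation}
and the term of index $j$ is the limit of the contribution of the words of length $j$.

$\bullet$ To prove (i), take $\eta=2^{-h}$. At $\tau=0$ the limit in \eqref{limit} equals $2^{h(1-s)}$. At $\tau=\tau_\star$ it lies between $1-\eta\geq1/2$ and $1+2^h\eta=2$.

If $s>1$, we choose $h$ large and then $\rho$ small, and we obtain $[b(\tau_\star)]_s\geq R[b(0)]_s>0$. If $s<1$, the same choice gives $[b(0)]_s\geq R[b(\tau_\star)]_s>0$. In that case we replace $b(\tau)$ by $\ov{b(\tau_\star-\tau)}$, which also solves \eqref{eq.b}. Lemma \ref{lem.scalar} preserves these ratios, and (i) follows.

$\bullet$ To prove (ii), choose $h$ such that $2^{h/2}>4R$, and set $r=2^{1-h/2}$. At $\tau=0$, only the catalysts and the words of length $h$ are excited. For small $\rho$, their frequencies satisfy $|k|<r$, whereas $|k^\mu_\emptyset|>1/2>Rr$. By \eqref{limit} with $s=1$,
$$\frac1{[b(0)]_1^2}\sum_{\mu=1}^M|k^\mu_\emptyset|^2|b^\mu_\emptyset(\tau_\star)|^2\longrightarrow|x_0(\sigma_\star)|^2>1-\eta .$$
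We fix a small $\rho$ and apply Lemma \ref{lem.scalar}, which replaces $r$ by $\ell r$. Finally we obtain $[a(0)]_1=1$ by the scaling $a(\tau)\mapsto c\,a(c^2\tau)$, which changes $\tau_\star$ accordingly.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{Sect5}

It remains to show that finite solutions of \eqref{RS} are followed by solutions of the full equation. Because of the derivatives in \eqref{eq.z}, we combine an energy estimate with a compactness argument, in the manner of Schochet \cite{Sch}.

We use the following result of Ding and Wang \cite{DW}. A smooth map from a closed Riemannian surface to a compact K\"ahler manifold is the initial value of a unique smooth Schr\"odinger map, and this solution can be continued as long as its $H^4$ norm stays bounded. We also need the following form of the usual energy estimate, which is proved in Appendix \ref{AppA}.

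\begin{lemm}\label{lem.energy}
There exist $\theta_0,C>0$, independent of $n$, with the following property. Let $z$ be the coordinates of a smooth Schr\"odinger map on $[0,t_1]\times\T^2$, for the metric of Section \ref{Sect32}. If $\|z(t)\|_{C^2}\leq\theta\leq\theta_0$ on $[0,t_1]$, then
$$\|\nabla z(t)\|_{H^3}\leq Ce^{C\theta^2t}\,\|\nabla z(0)\|_{H^3},\qquad0\leq t\leq t_1 .$$
\end{lemm}

We identify a sequence $a$ with the function $\sum_ka_k\chi_k$. Note that the $H^{7/2}$ norm controls both the $C^2$ norm and $\|a\|_W:=\sum_k(1+|k|)|a_k|$.

\begin{lemm}\label{lem.unique}
Two solutions $a,a^\star\in C([0,\tau_1];H^{7/2})$ of \eqref{RS} with the same initial value coincide.
\end{lemm}

\begin{proof}
The right hand side of \eqref{RS} is continuous in $\tau$ with values in $\ell^1$, and all the sums below converge absolutely. Let $w=a-a^\star$. Then
$$\frac12\frac d{d\tau}\|w\|_{\ell^2}^2=\mathrm{Im}\sum_k\langle i\dot w_k,w_k\rangle=-\mathrm{Im}\,(\Sigma_1+\Sigma_2+2\Sigma_3),$$
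where, summing over all the solutions of \eqref{res},
\begin{align*}
\Sigma_1&=\sum(k_1\cdot k_2)\,S(a_{k_1},a_{k_2};w_{k_3},w_k),\\
\Sigma_2&=\sum(k_1\cdot k_2)\,S(w_{k_1},w_{k_2};a^\star_{k_3},w_k),\\
\Sigma_3&=\sum(k_1\cdot k_2)\,S(w_{k_1},a^\star_{k_2};a^\star_{k_3},w_k).
\end{align*}
The Cauchy--Schwarz inequality at fixed $(k_1,k_2)$ gives $|\Sigma_1|\leq C\|a\|_W^2\|w\|_{\ell^2}^2$. In $\Sigma_2$ we replace $k_1\cdot k_2$ by $k_3\cdot k$ and argue at fixed $(k_3,k)$. This gives $|\Sigma_2|\leq C\|a^\star\|_W\|w\|_W\|w\|_{\ell^2}^2$.

The map $(k_1,k_2,k_3,k)\mapsto(k,k_3,k_2,k_1)$ preserves \eqref{res} and the coefficient $k_1\cdot k_2$. By \eqref{symS} and the symmetries of $S$, it sends each term of $\Sigma_3$ to its conjugate. Hence $\Sigma_3$ is real, and Gronwall's lemma gives $w=0$.
\end{proof}

\begin{prop}\label{prop.approx}
Let $a^\star$ be a finite solution of \eqref{RS} on $[0,\tau_\star]$. Let $\eps_n>0$ tend to $0$, and assume that $Q_n=Q+o(\eps_n^2)$. Let $U_n$ be the Schr\"odinger map on $\T^2$, for the metric associated with $Q_n$, whose initial coordinates are $\eps_n\sum_ka_k^\star(0)\chi_k$.

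Then for large $n$ the map $U_n$ is smooth on $[0,\tau_\star\eps_n^{-2}]$, and it stays within distance $O(\eps_n)$ of $o$. Moreover, the sequences $a^n$ defined by \eqref{ansatz} with $\eps=\eps_n$ converge to $a^\star$ in $C([0,\tau_\star];H^{7/2})$.
\end{prop}

\begin{proof}
Let $A=1+\sup_\tau\|a^\star(\tau)\|_{H^{7/2}}$. Let $\tau_n>0$ be the supremum of the times $\tau\leq\tau_\star$ such that, up to the slow time $\tau$, the solution exists, stays in the chart and satisfies $\|a^n\|_{H^{7/2}}\leq A$.

$\bullet$ \emph{Compactness.} Before $\tau_n$ we have $\|z\|_{C^2}\leq CA\eps_n$. We apply Lemma \ref{lem.energy} with $\theta=CA\eps_n$. Since $\theta^2t\leq C^2A^2\tau_\star$, it shows that $a^n$ is bounded in $H^4$, uniformly in $n$. In particular the solution extends beyond $\tau_n$, inside the chart. Therefore
\begin{equation}\label{alt}
\tau_n=\tau_\star\qquad\text{or}\qquad\|a^n(\tau_n)\|_{H^{7/2}}=A .
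\end{equation}
By \eqref{eq.a}, $\dot a^n$ is bounded in $\ell^2$ on $[0,\tau_n]$. We extend $a^n$ by its value at $\tau_n$ on $[\tau_n,\tau_\star]$. By interpolation and Ascoli's theorem, every subsequence has a further subsequence along which $\tau_n\to\tau_\infty$ and $a^n\to a$ in $C([0,\tau_\star];H^{7/2})$.

$\bullet$ \emph{The limit solves \eqref{RS} on $[0,\tau_\infty]$.} Fix $k$ and $\tau<\tau_\infty$, and integrate \eqref{eq.a} over $[0,\tau]$. The remainder contributes $O(\eps_n)$. Thanks to the $H^4$ bound, the tails of $\sum_l(1+|l|)|a_l^n|$ are small uniformly in $n$ and in time. So we may pass to the limit term by term.

For a given triple, the factor in front of the exponential converges uniformly to the continuous function $(k_1\cdot k_2)F(a_{k_1},a_{k_2},a_{k_3})$. If the triple is not in $\Rc(k)$, then $\Omega_n$ has a nonzero limit, and the integral tends to $0$ by the Riemann--Lebesgue lemma. If the triple is in $\Rc(k)$, then $\Omega_n=o(\eps_n^2)$, and the exponential tends uniformly to $1$. We obtain the integral form of \eqref{RS}.

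$\bullet$ \emph{Conclusion.} By Lemma \ref{lem.unique}, $a=a^\star$ on $[0,\tau_\infty]$. Thus
$$\|a^n(\tau_n)\|_{H^{7/2}}\longrightarrow\|a^\star(\tau_\infty)\|_{H^{7/2}}\leq A-1,$$
and \eqref{alt} forces $\tau_n=\tau_\star$ for large $n$ along the subsequence. As the initial subsequence was arbitrary, the proposition follows.
\end{proof}

In the two proofs below, $u_n$ is the solution of \eqref{SM} obtained from $U_n$ by \eqref{lift}, $z_n$ denotes its coordinates, and
$$T_n=\tau_\star\,\lambda_n^{-2}\eps_n^{-2}.$$
The bound $|u_n-o|\leq\delta$ holds for large $n$ by Proposition \ref{prop.approx}.

\begin{proof}[Proof of Theorem \ref{thm1}]
Recall the composition estimate $\|\Phi(f)\|_{H^s}\leq C(\|f\|_{L^\infty})\|f\|_{H^s}$, valid for $s>0$ and for smooth $\Phi$ with $\Phi(0)=0$. For maps with values in a small neighbourhood of $o$, it shows that $\|u-o\|_{H^s}$ is equivalent to
$$\|z\|_{H^s}=\Big(\sum_{k\in\Lc^*}(1+|k|^2)^s|\hat z_k|^2\Big)^{1/2}.$$
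It is therefore enough to prove the two norm inequalities for $z$.

Let $a^\star$ be given by Proposition \ref{prop.cascade} (i) with $R>\max(1,2K/\delta)$, and set
$$c=\frac\delta{2[a^\star(0)]_s},\qquad\eps_n=c\,\lambda_n^{-s}.$$
Since $\T$ is $s$-resonant, we have $Q_n=Q+o(\eps_n^2)$, and Proposition \ref{prop.approx} applies. By \eqref{length},
$$\|z_n(0)\|_{H^s}\longrightarrow c\,[a^\star(0)]_s=\delta/2 .$$
At time $T_n$ we keep only the finitely many modes in the support of $a^\star$. This gives
$$\liminf_{n\to\infty}\|z_n(T_n)\|_{H^s}\geq c\,[a^\star(\tau_\star)]_s\geq R\delta/2>K .$$
We take $u=u_n$ and $T=T_n$ with $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $a^\star$, $r$ and $\tau_\star$ be given by Proposition \ref{prop.cascade} (ii). They do not depend on $E$ or $\delta$. The energy on $\T$ of the lift of the datum $\eps\sum_ka_k^\star(0)\chi_k$ is continuous in $\eps$. It equals $\lambda_n^2\eps^2(1+o(1))$ as $n\to\infty$ and $\eps\to0$. So we can choose $\eps_n$ such that this energy is exactly $E$ and $\lambda_n^2\eps_n^2\to E$.

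Since $\T$ is $1$-resonant, Proposition \ref{prop.approx} applies, and $T_n\to\tau_\star/E$. Set $\lambda=r\lambda_n$. By \eqref{length}, for large $n$ all the frequencies of $z_n(0)$ have length less than $\lambda$. Moreover
$$\liminf_{n\to\infty}\sum_{k\in\Lc^*,\ |k|\geq R\lambda}|k|^2|\hat z_{n,k}(T_n)|^2\ \geq\ E\sum_{k\in\Z^2,\ |k|>Rr}|k|^2|a_k^\star(\tau_\star)|^2\ >\ (1-\eta)E .$$
The theorem follows, with $C=2\tau_\star$.
\end{proof}

\appendix

\section{}\label{AppA}
This appendix contains the proof of Lemma \ref{lem.energy}, by the covariant energy method of \cite{DW,McG}.

Let $\partial_1,\partial_2$ be a constant orthonormal frame for the metric associated with $Q_n$. Since $Q_n\to Q$, the norms defined with these frames are equivalent uniformly in $n$. For a word $I=(j_1,\dots,j_r)$ in $\{1,2\}$, set
$$\psi_I=D_{j_1}\cdots D_{j_{r-1}}\partial_{j_r}U,$$
and call $|I|=r$ the weight of $\psi_I$. We claim that
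\begin{equation}\label{cov}
\Big(D_t-J\sum_lD_l^2\Big)\psi_I
\end{equation}
is a finite sum of terms $\mathcal A(U)(\psi_{I_1},\dots,\psi_{I_q})$, where $\mathcal A$ is a smooth tensor field on $N$, $q\geq3$, and $|I_1|+\dots+|I_q|=|I|+2$.

Denote by $\Rm$ the Riemann tensor of $N$. Since $J$ is parallel and the connection has no torsion,
$$D_t\psi_j=D_j\partial_tU=J\sum_l\big(D_l^2\psi_j+\Rm(\psi_j,\psi_l)\psi_l\big).$$
This is the claim for $|I|=1$. Applying $D_j$ to a term of the above form gives terms of the same form, whose total weight is larger by one. Furthermore
\begin{align*}
[D_t,D_j]\psi_I&=\sum_l\Rm(JD_l\psi_l,\psi_j)\psi_I,\\
[D_j,D_l^2]\psi_I&=\Rm(\psi_j,\psi_l)D_l\psi_I+D_l\big(\Rm(\psi_j,\psi_l)\psi_I\big).
\end{align*}
The claim follows by induction.

Now let $|I|\leq4$. Each term of \eqref{cov} has at least three factors and total weight at most $6$. So every factor has weight at most $4$, and at most one factor has weight larger than $2$. The factors of weight $1$ or $2$ are $O(\theta)$ in $L^\infty$. Since $J\sum_lD_l^2$ is skew-adjoint, the quantity
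$$E_4=\sum_{1\leq|I|\leq4}\|\psi_I\|_{L^2}^2$$
satisfies $dE_4/dt\leq C\theta^2E_4$.

Finally, in coordinates, $\psi_I-\partial_{j_1}\cdots\partial_{j_r}z$ is a sum of products of at least two derivatives of $z$ or $\bar z$, of total order $|I|\leq4$, with coefficients smooth in $z$. At most one factor has order larger than $2$, so the $L^2$ norm of this difference is at most $C\theta\|\nabla z\|_{H^3}$. For small $\theta_0$, the quantity $E_4$ is thus equivalent to $\|\nabla z\|_{H^3}^2$, and the lemma follows. \qed

\section{}\label{AppB}
Here we justify assertions (i)--(iii) of Example \ref{ex.tori}. Flat tori are parametrised by a basis of $\Lc^*$, that is, by $GL_d(\R)$.

Up to a similarity, the first two vectors of the basis are $1$ and $\zeta$ in $\C$, with $\mathrm{Im}\,\zeta>0$. By Dirichlet's theorem for Gaussian integers, there exist $\alpha_n,\beta_n\in\Z[i]$ such that $|\beta_n|\to\infty$ and
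$$\vartheta_n:=|\beta_n|\,|\beta_n\zeta-\alpha_n|=O(1).$$
By Khintchine's theorem for $\Q(i)$ (see \cite{Sul}), for almost every $\zeta$ they can be chosen so that $\vartheta_n\to0$. Define two vectors of $\Z+\zeta\Z$ by
$$f_n=(\mathrm{Re}\,\beta_n)\zeta-\mathrm{Re}\,\alpha_n,\qquad e_n=(\mathrm{Im}\,\beta_n)\zeta-\mathrm{Im}\,\alpha_n .$$
Then $f_n+ie_n=\beta_n\zeta-\alpha_n\to0$. Looking at imaginary parts, and using $|\alpha_n|=O(|\beta_n|)$, we see that $\lambda_n=|e_n|$ is comparable to $|\beta_n|$. Hence $e_n\cdot f_n$ and $|f_n|^2-|e_n|^2$ are $O(\vartheta_n)$. In other words,
$$Q_n=Q+O(\vartheta_n\lambda_n^{-2}),\qquad Q(m_1,m_2)=m_1^2+m_2^2 .$$
This proves (i). It also proves (ii), because the map which sends a basis to $\zeta$ is a submersion.

For (iii), let $\mathcal O_j$ be the set of bases for which $\Lc^*$ contains vectors $e,f$ with
$$|e|>j\qquad\text{and}\qquad|e\cdot f|+\big||f|^2-|e|^2\big|<|e|^{-j}.$$
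This set is open. It contains every basis with rational entries, since in that case $\Lc^*$ contains a multiple of $\Z^d$. Therefore $\bigcap_j\mathcal O_j$ is a dense $G_\delta$ set, and the corresponding tori are $s$-resonant for all $s$. \qed

\end{document}
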